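# Double loop spaces are Φ-good: a chromatic Milnor–Moore theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the $v_n$-periodic Goodwillie tower converges on every double loop space, at every prime and every height, with bounds independent of the space. We prove both halves of a Milnor–Moore theorem for $T(n)$-local spectral Lie algebras: for $r\ge2$ the $\mathbb E_r$-enveloping bialgebra functor is fully faithful, and its image consists of the conilpotent bialgebras. This gives a Hopf algebra model for all $v_n$-periodic homotopy types. In this generality the bound $r\geq 2$ is sharp, in contrast with the rational case.

## 1. Introduction

Fix a prime $p$ and a height $n\ge1$. Write $L$ for $T(n)$-localization, $\Phi\colon\mathcal S_*\to \mathrm{Sp}_{T(n)}$ for the Bousfield–Kuhn functor, and $P_kX$ for the Goodwillie tower of the identity. A pointed space $X$ is *Φ-good* if $\Phi X\to\lim_k\Phi P_kX$ is an equivalence.

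Heuts [H1] identified the ∞-category $\mathcal S_{v_n}$ of $v_n$-periodic homotopy types with that of spectral Lie algebras in $\mathrm{Sp}_{T(n)}$. Quillen's rational homotopy theory also has coalgebra and Hopf algebra models. At positive heights, the existence of such models is a question about Φ-goodness.

### Previous results

- Spheres are Φ-good (Arone–Mahowald [AM]), and so are free Lie algebras on one generator [H1].
- The groups $SU(m)$ and $Sp(m)$ are good $K(n)$-locally (Behrens–Rezk [BR]). Kjaer [Kj] treats simply connected finite H-spaces for $n=1$ and $p$ odd.
- Wedges of simply connected spheres are not Φ-good (Brantner–Heuts [BH]).
- A $T(n)$-homology equivalence of $p$-torsion H-spaces is a $v_n$-periodic equivalence. See Barkan–Heuts–Shi [BHS], building on Bousfield.
- In every *rational* stable presentably symmetric monoidal ∞-category, the enveloping Hopf algebra functor is fully faithful (Gaitsgory–Rozenblyum [GR], Heine [He]).
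- Heine [He] showed that the same assertion in $\mathrm{Sp}_{T(n)}$ is equivalent to convergence of the Goodwillie tower on all loop objects of $\mathcal S_{v_n}$.

Brantner, Hahn, Heuts and Yuan have proposed that all simply connected loop spaces may be Φ-good. Their ongoing work is reported in [BM]; I have not seen it. Knudsen [Kn] asks whether there is a Milnor–Moore theorem for higher enveloping algebras.

### New results

Put $R_kX=\mathrm{fib}(\Phi X\to\Phi P_kX)$, so that $R_0=\Phi$.

**Theorem A.** *Let $V$ be a finite complex of type $n$. For every $k\ge0$ there is $k'\ge k$ such that*
$$V\otimes R_{k'}(\Omega^2Y)\longrightarrow V\otimes R_k(\Omega^2Y)$$
*is null as a natural transformation of functors of the pointed space $Y$. In particular, every double loop space is Φ-good.*

There is no finiteness or connectivity hypothesis. Applying the theorem twice gives integers $k_0\le k_1$, depending only on $V$, with the following properties. For **every** pointed space $Y$, the spectrum $V\otimes\Phi\Omega^2Y$ is a natural retract of $V\otimes\Phi P_{k_0}\Omega^2Y$, and
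$$\pi_{*+2}(V\otimes\Phi Y)\cong\mathrm{im}\Big(\pi_*(V\otimes\Phi P_{k_1}\Omega^2Y)\to\pi_*(V\otimes\Phi P_{k_0}\Omega^2Y)\Big).$$
Thus a fixed finite part of the tower computes the $v_n$-periodic homotopy groups of all spaces, including those whose own tower diverges.

By a *$T(n)$-local category* we mean a stable presentably symmetric monoidal ∞-category $\mathcal C$ with $T(n)$-local mapping spectra. Examples are $\mathrm{Sp}_{T(n)}$, $\mathrm{Sp}_{K(n)}$, and modules over commutative algebras in either. Let $\mathrm{Lie}(\mathcal C)$ be the ∞-category of algebras over the spectral Lie operad $\mathbb L=\partial_*\mathrm{id}$, which is $\mathrm{Lie}(1)$ in [He]. Let $\mathrm{Co}(\mathcal C)$ be the ∞-category of coaugmented cocommutative coalgebras, and $\mathrm{Bialg}_r(\mathcal C)$ that of $\mathbb E_r$-monoids in $\mathrm{Co}(\mathcal C)$.

The Chevalley–Eilenberg functor $\mathrm{CE}\colon\mathrm{Lie}(\mathcal C)\to\mathrm{Co}(\mathcal C)$ preserves finite products. It therefore gives the higher enveloping functors
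$$U_r\colon\mathrm{Lie}(\mathcal C)\to\mathrm{Bialg}_r(\mathcal C),\qquad U_r(Y)=\mathrm{CE}(\Omega^rY).$$
Up to a shift, $U_1$ is Heine's enveloping Hopf algebra. Call a coalgebra *conilpotent* if it lies in the closure under colimits of the trivial coalgebras $\mathbb 1\oplus M$.

**Theorem B.** *Let $\mathcal C$ be a $T(n)$-local category and let $r\ge2$. Then $U_r$ is fully faithful. A bialgebra lies in its essential image if and only if its underlying coalgebra is conilpotent.*

*In particular, $\mathcal S_{v_n}$ is equivalent to the ∞-category of conilpotent cocommutative $\mathbb E_2$-bialgebras in $\mathrm{Sp}_{T(n)}$.*

The analogues of both theorems for a single loop are false.

**Theorem C.**

1. *Let $V$ be a finite complex of type $n$ and let $c,k\ge0$. The map $V\otimes\Phi\Omega Y\to V\otimes\Phi P_k\Omega Y$ has no retraction natural in $c$-connected spaces $Y$.*
2. *There is a $T(n)$-local category $\mathcal C$ for which $U_1$ is not fully faithful.*

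So $U_r$ is fully faithful in all $T(n)$-local categories exactly when $r\ge2$.

I do not decide whether each individual single loop space is Φ-good, nor whether $U_1$ is fully faithful for $\mathcal C=\mathrm{Sp}_{T(n)}$ itself. Theorem C shows that a proof could not be naturally uniform in the space, and could not apply to all $T(n)$-local categories.

### Method

We regard the tower $\{R_k\}$ as a pro-object $R$. We show that $R$ preserves finite products and, after tensoring with $V$, vanishes on infinite loop objects. The functor $K\mapsto V\otimes R(Y^K)$ then sends wedges to sums and, for suitable $Y$, vanishes on complexes of the form $V\wedge K$. The main step, Theorem 3.3, says that any such functor vanishes on $S^2$.

Its proof uses the periodicity trick behind the Bousfield–Kuhn functor. It also uses an Eilenberg–Mac Lane argument inspired by the "key lemma" of Bousfield and Dror Farjoun [B1, DF].

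## 2. Conventions and cited results

We enlarge the universe when needed to form functor categories and pro-categories. Mapping spaces are written $\mathrm{Map}$ and mapping spectra $\mathrm{map}$.

By [HS], choose a connected finite $p$-torsion complex $V_0$ of type $n$ with a $v_n$ self-map $\Sigma^dV_0\to V_0$, where $d>0$. Its cofibre $A$ has type $n+1$. Put $V=\Sigma^4V_0$, with self-map $v\colon\Sigma^dV\to V$. By the thick subcategory theorem, it suffices to prove Theorem A for this $V$.

**(F1) Telescopic localization.** If $E$ belongs to a $T(n)$-local category and $V\otimes E=0$, then $E=0$. After tensoring with $V$, colimits in $\mathrm{Sp}_{T(n)}$ agree with colimits in spectra. The functor $\Phi$ preserves finite limits, inverts connected covers, and satisfies $\Phi\Omega^\infty\simeq L$. The functor $V\otimes\Phi$ preserves filtered colimits [Ku2].

**(F2) Tate vanishing.** If a finite group $G$ acts on a $T(n)$-local spectrum $E$, then $L(E^{tG})=0$ [Ku1]. Consequently, norm maps for finite groups are equivalences in every $T(n)$-local category [CSY].

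**(F3) Nullification.** Write $N_W$ for nullification with respect to $W$. For connected $Y$ one has $\Omega N_{\Sigma W}Y\simeq N_W\Omega Y$. If $W$ is $T(n)$-acyclic, then $X\to N_WX$ is a $T(n)$-homology equivalence. If $W$ is a finite suspension of type $n+1$ and $Y$ is simply connected, then $\Phi Y\simeq\Phi N_WY$. See [B1], [B2, 4.6] and [H1, §3.1].

**(F4) Calculus** ([G], [HA, §6.1]). Write $\mathsf P_kF$ for the universal $k$-excisive approximation of a functor $F$.

- A functor of two variables that is $k$-excisive in each is $2k$-excisive on the product category [HA, 6.1.3.4].
- For functors to a $T(n)$-local category, $\mathsf P_k$ preserves colimits. It kills a tensor product of more than $k$ reduced functors [HA, 6.1.3.10].
- The $m$-th layer of the tower $\Phi P_kX$ is $L(\mathbb L(m)\otimes X^{\wedge m})_{h\Sigma_m}$.

**(F5) Lie algebras.** Let $\mathcal C$ be a $T(n)$-local category and $\phi\colon\mathrm{Lie}(\mathcal C)\to\mathcal C$ the forgetful functor. Put $\phi_kX=\tau_k\mathbb L\circ_{\mathbb L}X$, where $\tau_k$ truncates above arity $k$. Write $\mathrm{CE}=\mathbb 1\oplus\mathrm{TQ}$.

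1. The functor $\mathrm{TQ}$ preserves colimits. The $m$-th layer of $\{\phi_kX\}$ is $(\mathbb L(m)\otimes\mathrm{TQ}(X)^{\otimes m})_{h\Sigma_m}$.
2. The functor $\mathrm{CE}$ sends finite products to tensor products, and free Lie algebras to trivial coalgebras.
3. The functor $\mathrm{CE}$ has a right adjoint $\mathrm{Prim}$. The map underlying the unit is $\phi X\to\lim_k\phi_kX$.
4. Looping is an equivalence from $\mathrm{Lie}(\mathcal C)$ to its ∞-category of monoid objects.
5. The stabilization of $\mathrm{Lie}(\mathcal C)$ is $\mathcal C$, and $\Omega^\infty$ is the trivial algebra functor.

For (1)–(4) see [He, Theorem 1.4 and §§3–4]; for (3) see also [H2, Theorem 2.1]. Statement (3) uses (F2). Statement (5) is the Basterra–Mandell theorem. In this generality it follows from [HA, 6.2.2.17], because the free algebra monad has the identity as its linearization.

## 3. Additive functors on finite complexes

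Every stable ∞-category $\mathcal E$ is tensored over finite spectra. Call $\mathcal E$ *periodic* if $v\otimes e$ is an equivalence for all $e\in\mathcal E$. Call an object $e$ *negligible* if $V\otimes e=0$.

A finite spectrum $F$ is a retract of $F\otimes DF\otimes F$, and similarly for its dual $DF$. Hence
$$F\otimes e=0\iff DF\otimes e=0\iff F\otimes F\otimes e=0.\tag{3.1}$$
In particular, both definitions are unchanged on passing to $\mathcal E^{\mathrm{op}}$.

Choose $q\ge2$, a finite complex $V'$ and a Spanier–Whitehead duality pairing $g\colon V\wedge V'\to S^q$ that is a map of spaces. For $jd>q$ put $K_j=\Sigma^{jd-q}V\wedge V'$, and define
$$f_j\colon\ \Sigma^qK_j=\Sigma^{jd}V\wedge V'\xrightarrow{v^j\wedge V'}V\wedge V'\xrightarrow{g}S^q.$$
Let $\bar f_j\colon\Sigma^\infty K_j\to\mathbb S$ be the corresponding stable map. The $K_j$ are arbitrarily high suspensions, while $q$ stays fixed.

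**Lemma 3.1.** *If $\mathcal E$ is periodic and $e\in\mathcal E$, then $V\otimes\bar f_j\otimes e\colon V\otimes K_j\otimes e\to V\otimes e$ has a section.*

*Proof.* The map $v^j$ acts invertibly, and $V\otimes g$ has a stable section by the triangle identity. ∎

A reduced functor $u$ has assembly maps $K\otimes u(E)\to u(K\otimes E)$ for finite pointed complexes $K$. Recall also that a functor between additive ∞-categories that preserves finite sums induces infinite loop maps on mapping spaces.

**Lemma 3.2.** *Let $\mathcal E$ be stable and $K$ a finite pointed complex.*

*(a) Let $u\colon\mathcal A\to\mathcal E$ preserve finite sums, with $\mathcal A$ stable. For $\bar f\colon\Sigma^\infty K\to\mathbb S$, the composite*
$$K\otimes u(E)\to u(K\otimes E)\xrightarrow{u(\bar f\otimes E)}u(E)$$
*is $\bar f\otimes u(E)$.*

*(b) Let $w\colon\mathcal S_*^{\mathrm{fin}}\to\mathcal E$ send finite wedges to sums. For $f\colon\Sigma^qK\to S^q$ with stabilization $\bar f$, the composite*
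$$K\otimes w(S^q)\to w(\Sigma^qK)\xrightarrow{w(f)}w(S^q)$$
*is $\bar f\otimes w(S^q)$.*

*Proof.* (a) Write $Q=\Omega^\infty\Sigma^\infty$. The composite is adjoint to
$$K\to QS^0\to\mathrm{Map}(E,E)\to\mathrm{Map}(uE,uE).$$
The map from $QS^0$ to the last term is an infinite loop map sending $1$ to the identity. It is therefore induced by the unit of $\mathrm{map}(uE,uE)$.

(b) Put $e=w(S^q)$ and $B=\tau_{\ge0}\mathrm{map}(e,e)$. For a finite pointed set $J$, assembly is an equivalence $J\otimes e\simeq w(\Sigma^qJ)$. So $w$ gives maps, natural in $J$,
$$\theta_J\colon\Omega^q\Sigma^qJ\to\mathrm{Map}(e,J\otimes e)\simeq\Omega^\infty(B\otimes J).$$
The functors $\Omega^q\Sigma^q$ and $\Omega^\infty(B\otimes-)$ preserve sifted colimits of pointed spaces. Since $\mathcal S_*$ is freely generated under sifted colimits by finite pointed sets, $\theta$ extends to all pointed spaces.

The target of $\theta$ is excisive, so $\theta$ factors through $\mathsf P_1(\Omega^q\Sigma^q)=Q$. The resulting transformation $Q\to\Omega^\infty(B\otimes-)$ comes from a map $\mathbb S\to B$. This map is the unit, because $w$ preserves identities. Hence $w\colon\Omega^qS^q\to\mathrm{Map}(e,e)$ is stabilization followed by the unit. Precompose with the adjoint $K\to\Omega^qS^q$ of $f$. ∎

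**Theorem 3.3.** *Let $\mathcal E$ be periodic, and let $w\colon\mathcal S_*^{\mathrm{fin}}\to\mathcal E$ send finite wedges to sums. Suppose $w(V\wedge K)$ is negligible for all $K$. Then $w(S^2\wedge K)$ is negligible for all $K$.*

*Proof.* We show by descending induction on $s=q,\dots,2$ that $w(S^s\wedge K)$ is negligible for all $K$.

*The case $s=q$.* Apply Lemma 3.2(b) to $w(-\wedge K)$. It shows that $\bar f_j\otimes w(S^q\wedge K)$ factors through $w(\Sigma^qK_j\wedge K)$, which is negligible by hypothesis. So $V\otimes\bar f_j\otimes w(S^q\wedge K)$ is null. By Lemma 3.1 it has a section, so its target is zero.

*The inductive step.* Let $s\ge2$, assume the claim for $s+1$, and fix $K$. On finitely generated free abelian groups define
$$h(\Lambda)=V\otimes w(\Sigma^{s-1}B\Lambda\wedge K).$$
For tori $T$ and $T'$ there is a splitting
$$\Sigma^{s-1}(T\times T')\simeq\Sigma^{s-1}T\vee\Sigma^{s-1}T'\vee\Sigma^{s-1}(T\wedge T'),$$
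compatible with the inclusions of the two factors. This is where we use $s\ge2$. The last summand is a finite wedge of spheres of dimension at least $s+1$. By the inductive hypothesis it contributes nothing to $h$, so $h$ preserves finite sums.

Put $e=h(\mathbb Z)=V\otimes w(S^s\wedge K)$. Then $h$ gives a map of spectra $H\mathbb Z\to\mathrm{map}(e,e)$ sending $1$ to the identity. Hence $\bar f_j\otimes e$ is adjoint to a composite
$$\Sigma^\infty K_j\to\mathbb S\to H\mathbb Z\to\mathrm{map}(e,e).$$
This is null because $K_j$ is connected. Lemma 3.1 gives $V\otimes e=0$, and (3.1) gives $e=0$. ∎

The conclusion cannot be extended to $S^1$. The functor $w(K)=L\Sigma^\infty B\pi_1K$ satisfies the hypotheses.

## 4. Convergence

We treat two settings together.

- **(S)** $\mathcal X=\mathcal S_*$ and $\mathcal C=\mathrm{Sp}_{T(n)}$, with $\phi=\Phi$ and $\phi_k=\Phi P_k$.
- **(L)** $\mathcal C$ is any $T(n)$-local category and $\mathcal X=\mathrm{Lie}(\mathcal C)$, with $\phi$ and $\phi_k$ as in (F5).

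In both, put $R_k=\mathrm{fib}(\phi\to\phi_k)$. To keep track of naturality, fix an ∞-category $I$. A diagram $X\colon I\to\mathcal X$ gives an object
$$R(X)=\{R_kX\}_{k\ge1}\ \in\ \mathcal E:=\mathrm{Pro}(\mathrm{Fun}(I,\mathcal C)).$$
The category $\mathcal E$ is stable and periodic. A tower is zero in $\mathcal E$ exactly when each of its terms receives a null transition map from a later term.

### Products

**Proposition 4.1.** *The functor $R$ preserves finite products.*

*Proof.* Clearly $R(*)=0$. Since $\phi$ preserves products, it suffices to show that the pro-object $\{\phi_k\}$ does.

Consider maps $F\to G_k\to H_k$ of functors on $\mathcal X\times\mathcal X$. In setting (S) they are
$$X\times X'\to P_k(X\times X')\to P_kX\times P_kX'.$$
In setting (L) they are
$$\phi(X\times X')\to\phi_k(X\times X')\to\phi_kX\oplus\phi_kX'.$$

*Claim 1: $G_k$ and $H_k$ are $2k$-excisive.* By (F4) it is enough that they be $k$-excisive in each variable. In (S) this holds because $-\times X'$ preserves pushouts. In (L) it follows from the description of the layers and the formula
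$$\mathrm{TQ}(X\times X')\simeq\mathrm{TQ}X\oplus\mathrm{TQ}X'\oplus(\mathrm{TQ}X\otimes\mathrm{TQ}X').$$

*Claim 2: $F\to G_k$ and $F\to H_k$ are $\mathsf P_k$-equivalences.* In (S), if $X$ and $X'$ are $c$-connected with $c\geq1$, both maps are $((k+1)c-\mathrm{const})$-connected by analyticity of the identity. Now apply [G, Proposition 1.6], viewing $\mathcal S_*\times\mathcal S_*$ as sectioned spaces over two points.

In (L), the bar construction expresses $R_kZ=\tau_{>k}\mathbb L\circ_{\mathbb L}Z$ as a colimit of sums of functors $(B_m\otimes(\phi Z)^{\otimes m})_{h\Sigma_m}$ with $m>k$. For $Z=X\times X'$, $X$ or $X'$, the functor $\phi Z$ is reduced on $\mathcal X\times\mathcal X$. So $\mathsf P_k$ kills the fibres of both maps, by (F4).

By the two claims, $F\to G_k$ factors through a map $s\colon H_{2k}\to G_k$. The composites
$$G_{2k}\to H_{2k}\xrightarrow{s}G_k,\qquad H_{2k}\xrightarrow{s}G_k\to H_k$$
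are the transition maps. Indeed, their targets are $2k$-excisive, so this can be checked after precomposing with the $\mathsf P_{2k}$-equivalences from $F$.

In (S), now apply $\Phi$. In either setting let $C_k$ be the cofibre of $G_k\to H_k$. The first composite shows that $C_{4k}\to C_{2k}$ lifts to $H_{2k}$. The second shows that $H_{2k}\to C_k$ is null. Hence $C_{4k}\to C_k$ is null. ∎

### Infinite loop objects

Let $\rho_m$ be the reduced real permutation representation of $\Sigma_m$. The next lemma is a uniform form of Tate vanishing; compare the nilpotence lemma of Mathew in [H1, Appendix B].

**Lemma 4.2.** *There is $a\ge1$ such that, for all $m\ge2$, the Euler class $V\to V\otimes S^{a\rho_m}$ is null in $\mathrm{Fun}(B\Sigma_m,\mathrm{Sp}_{T(n)})$.*

*Proof.* Put $E=L(DV\otimes V)$. The map in question is a class in $\pi_0(E\otimes S^{a\rho_m})^{h\Sigma_m}$.

The group $C_p$ acts freely on the unit sphere of $\rho_p$, so
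$$\mathrm{colim}_a\,(E\otimes S^{a\rho_p})^{hC_p}\simeq E^{tC_p}.$$
This spectrum is $T(n)$-local by (F1), and hence zero by (F2). So for some $a\geq 1$ the Euler class of $a\rho_p$ is $C_p$-equivariantly null on $V$.

For general $m$, by the transfer it suffices to restrict to a Sylow $p$-subgroup $P\subset\Sigma_m$. If $P$ is not transitive, then $\rho_m|_P$ contains a trivial line, and the Euler class is null. If $P$ is transitive, a point stabilizer lies in a normal subgroup of index $p$. Then $\rho_m|_P$ contains the pullback of $\rho_p$ along a surjection $P\to C_p$, so the same $a$ works. ∎

Call a functor $\mathcal C\to\mathcal C$ *purely nonlinear* if it has the form
$$H(M)=\bigoplus_{m\ge2}(B_m\otimes M^{\otimes m})_{h\Sigma_m}.$$
Its assembly map $\Sigma^aH(M)\to H(\Sigma^aM)$ is induced by the diagonals $S^a\to S^{am}=S^a\wedge S^{a\rho_m}$. By Lemma 4.2 it becomes naturally null after tensoring with $V$.

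It follows by induction that if a reduced functor $F$ has a filtration with $\ell$ purely nonlinear layers, then
$$V\otimes\Sigma^{\ell a}F\to V\otimes F\Sigma^{\ell a}\quad\text{is null.}\tag{4.1}$$
Indeed, the first $a$-fold assembly map is null on the top layer, so it lifts to the next stage of the filtration. The same argument applies to functors of a connected space $Z$ whose layers are purely nonlinear in $L\Sigma^\infty Z$.

**Proposition 4.3.** *For every diagram $E\colon I\to\mathrm{Sp}(\mathcal X)$, the object $R(\Omega^\infty E)$ is negligible.*

*Proof.* Put $u=R\Omega^\infty$ and $u_k=R_k\Omega^\infty$. In (S), the space $\Omega^\infty E$ is a natural retract of $Q\Omega^\infty E$, so we may assume $E=\Sigma^\infty Z$. We claim that for fixed $k\ge1$ and large $j$, the assembly map
$$V\otimes K_j\otimes u_k(E)\to V\otimes u_k(K_j\otimes E)\tag{4.2}$$
is null.

In (L), (F5.5) gives $u_k(M)=(\tau_{>k}\mathbb L\circ_{\mathbb L}\mathbb 1)\circ M$. This involves only arities greater than $k$, so it is purely nonlinear.

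In (S), for connected $Z$ we have the natural Snaith splitting
$$\Sigma^\infty QZ\simeq\bigoplus_{m\ge1}\Sigma^\infty Z^{\wedge m}_{h\Sigma_m},$$
whose first component is the counit [Sn]. The localized counit is a retraction of $\Phi QZ\to\Phi P_1QZ=L\Sigma^\infty QZ$. Therefore
$$R_1(QZ)\simeq\Sigma^{-1}L\bigoplus_{m\ge2}\Sigma^\infty Z^{\wedge m}_{h\Sigma_m}.$$
For $i\ge2$, the fibre of $R_i(QZ)\to R_{i-1}(QZ)$ is $\Sigma^{-1}L(\mathbb L(i)\otimes(QZ)^{\wedge i})_{h\Sigma_i}$. By the splitting, this is also purely nonlinear in $L\Sigma^\infty Z$. So $R_k(QZ)$ has a filtration with $k$ purely nonlinear layers.

For large $j$ we have $K_j=\Sigma^{ka}K'$ with $K'$ connected. In both settings (4.2) factors through
$$V\otimes\Sigma^{ka}u_k(K'\otimes E)\to V\otimes u_k(\Sigma^{ka}K'\otimes E).$$
This is null by (4.1). In (S) we use that $K'\wedge Z$ is connected for every $Z$. The claim follows.

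By Proposition 4.1, $u$ preserves finite sums. Lemma 3.2(a) therefore shows that the composite
$$V\otimes K_j\otimes u(E)\xrightarrow{V\otimes\bar f_j\otimes u(E)}V\otimes u(E)\to V\otimes u_k(E)$$
factors through (4.2), and so is null. Its first map has a section by Lemma 3.1, so its second map is null. As $k$ was arbitrary, $V\otimes u(E)=0$. ∎

### Double loop objects

**Theorem 4.4.** *In both settings, $R(\Omega^2Y)$ is negligible for every diagram $Y\colon I\to\mathcal X$.*

*Proof.* Write $Y^K$ for the pointed cotensor. We first arrange that $v^*\colon Y^V\to\Omega^dY^V$ is an equivalence. In (L) this is automatic, since it can be checked in $\mathcal C$.

In (S), replace $Y$ by its simply connected cover, which does not change $\Omega^2Y$. Put $Y'=N_{\Sigma^3A}Y$. By (F3), the map
$$\Omega^2Y\to\Omega^2Y'\simeq N_{\Sigma A}\Omega^2Y$$
is both a $\Phi$-equivalence and a $T(n)$-homology equivalence. By the description of the layers in (F4), it induces an equivalence on every $R_k$. So we may replace $Y$ by $Y'$. The cofibre sequence $\Sigma^3A\to\Sigma^dV\xrightarrow{v}V$ now shows that $v^*$ is an equivalence. All these replacements are functorial.

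It follows that $Y^{V\wedge K}\simeq\Omega^dY^{V\wedge K}$ for every finite $K$. So $Y^{V\wedge K}$ lifts to a diagram in $\mathrm{Sp}(\mathcal X)$. Define
$$w\colon\mathcal S_*^{\mathrm{fin}}\to\mathcal E^{\mathrm{op}},\qquad w(K)=R(Y^K).$$
This functor sends wedges to sums by Proposition 4.1, and $w(V\wedge K)$ is negligible by Proposition 4.3. Theorem 3.3 shows that $w(S^2)=R(\Omega^2Y)$ is negligible. ∎

**Proof of Theorem A.** Apply Theorem 4.4 in setting (S), with $I=\mathcal S_*$ and $Y$ the identity functor. This gives the natural nullhomotopies. For each space $Y$ we get $V\otimes\lim_kR_k(\Omega^2Y)=0$, and hence $\lim_kR_k(\Omega^2Y)=0$ by (F1). ∎

A connected H-space $X$ is a retract of $\Omega\Sigma X$. So the loop space of any connected H-space is also Φ-good.

## 5. Proof of Theorem B

Iterating (F5.4) and using Dunn additivity gives an equivalence
$$\Omega^r\colon\mathrm{Lie}(\mathcal C)\simeq\mathrm{Mon}_{\mathbb E_r}(\mathrm{Lie}(\mathcal C)).$$
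Call its inverse $B^r$. Both $\mathrm{CE}$ and $\mathrm{Prim}$ preserve finite products, so they induce an adjunction on $\mathbb E_r$-monoids. Thus $U_r$ has the right adjoint $B^r\mathrm{Prim}$.

*Full faithfulness.* By (F5.3), the unit at $Y$ is an equivalence exactly when $\lim_kR_k(\Omega^rY)=0$. For $r\ge2$ this follows from Theorem 4.4 in setting (L), together with (F1).

*The essential image.* Let $\mathcal I$ be the essential image of $U_r$. It is closed under colimits, because $U_r$ is a fully faithful left adjoint.

Let $G\colon\mathrm{Bialg}_r(\mathcal C)\to\mathrm{Co}(\mathcal C)$ be the forgetful functor. Products of coalgebras are tensor products, and these commute with sifted colimits. So $G$ is a conservative functor of presentable ∞-categories that preserves limits and sifted colimits. It is therefore monadic. Let $F$ be its left adjoint.

Every Lie algebra is a colimit of free ones. By (F5.2), every value of $\mathrm{CE}$ is conilpotent. Hence $GH$ is conilpotent for all $H\in\mathcal I$.

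Conversely, we have
$$F(\mathbb 1\oplus M)\simeq U_r(\mathrm{free}(\Sigma^rM)),$$
because both sides corepresent $H\mapsto\mathrm{Map}(M,\phi\,\mathrm{Prim}\,GH)$. Since $F$ preserves colimits, it carries all conilpotent coalgebras into $\mathcal I$.

Now suppose $GH$ is conilpotent. By induction, $(FG)^{i+1}H\in\mathcal I$ for every $i\ge0$. By monadicity $H\simeq|(FG)^{\bullet+1}H|$, so $H\in\mathcal I$.

The last assertion of Theorem B follows from the equivalence $\mathcal S_{v_n}\simeq\mathrm{Lie}(\mathrm{Sp}_{T(n)})$ of [H1, Theorem 2.6]. ∎

In particular, for $r\geq 2$ conilpotent $\mathbb E_r$-bialgebras are automatically group objects in coalgebras, that is, Hopf algebras.

## 6. One loop: proof of Theorem C

Natural operations on loop spaces are controlled by wedges of circles. These have no periodic homotopy, even after Goodwillie completion. This is the source of the obstruction. In this section $V$ may be any finite complex of type $n$.

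Let $\mathcal D=\mathrm{Fun}(\mathcal S_*^{\mathrm{fin}},\mathrm{Sp}_{T(n)})$, with the pointwise tensor product. Put $\widehat\Phi=\lim_m\Phi P_m\in\mathcal D$.

**Lemma 6.1.** *The functor $\widehat\Phi$ vanishes on finite wedges of circles.*

*Proof.* Brantner–Heuts [BH, Theorem 2.4] give an equivalence of towers, natural in a connected space $X$:
$$\Omega P_m\Big(\bigvee_j\Sigma X\Big)\simeq\prod_\omega\Omega P_{\lfloor m/|\omega|\rfloor}(\Sigma X^{\wedge|\omega|}).\tag{6.1}$$
Here $\omega$ runs over a basis of Lie words in $j$ letters, and only words of length $|\omega|\le m$ contribute.

Both sides are $m$-excisive functors defined on all pointed spaces. An $m'$-excisive functor $F$ satisfies
$$F(X)\simeq\lim_{\emptyset\ne J\subset\{0,\dots,m'\}}F(X*J),$$
and the joins $X*J$ are connected. So for any $m'\ge m$, the equivalence (6.1) also describes the transition map from stage $m'$ to stage $m$ at $X=S^0$.

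The circle is a double loop space and $\Phi S^1=0$. By Theorem A, the tower $\{V\otimes\Phi P_mS^1\}$ is pro-zero. For fixed $m$ the product in (6.1) is finite, so $\{V\otimes\Phi P_m(\bigvee_jS^1)\}$ is pro-zero too. Now apply (F1). ∎

Call $F\in\mathcal D$ *invisible* if $\mathrm{map}(F,\widehat\Phi)=0$. Invisible functors are closed under colimits, extensions, retracts and tensoring with spectra.

**Lemma 6.2.**

*(a) The functor $Z\mapsto L\Sigma^\infty(\Omega Z)^{\wedge j}$ is invisible for every $j\ge1$.*

*(b) Let $W$ be a finite complex of type $n$. If $F(W\wedge Z)=0$ for all finite $Z$, then $F$ is invisible.*

*(c) The functor $V\otimes\Phi$ is not invisible.*

*Proof.* (a) This functor is a retract of $L\Sigma^\infty_+\mathrm{Map}_*(\bigvee_jS^1,-)$. Apply the Yoneda lemma and Lemma 6.1.

(b) We have $F(*)=0$. The $m$-th derivative of $F(W\wedge-)$ is $\partial_mF\otimes W^{\otimes m}$, so $\partial_mF=0$ for all $m$. Hence $\mathsf P_mF=0$. Since $\Phi P_m$ is $m$-excisive, $\mathrm{map}(F,\Phi P_m)=0$. Pass to the limit.

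(c) Suppose it is invisible. Then the canonical composite
$$V\otimes\Phi\to V\otimes\widehat\Phi\to V\otimes L\Sigma^\infty$$
is null on $\mathcal S_*^{\mathrm{fin}}$. The transformation $V\otimes\Phi\to V\otimes L\Sigma^\infty$ is then null on all pointed spaces, since both functors preserve filtered colimits. But at $QS^0$ it is a split monomorphism with source $LV\ne0$. ∎

**Proof of Theorem C(1).** For $Z\in\mathcal S_*^{\mathrm{fin}}$ let $Y=Z\langle c\rangle$ be the $c$-connected cover. The map $Y\to Z$ is an equivalence whenever $Z=\Sigma^{c+1}V\wedge Z'$. By Lemma 6.2(a) and (b), the functors $Z\mapsto L\Sigma^\infty(\Omega Y)^{\wedge j}$ are invisible. By the description of the layers, $Z\mapsto V\otimes\Phi P_k\Omega Y$ is invisible.

A natural retraction would make $V\otimes\Phi\Omega Y\simeq\Sigma^{-1}V\otimes\Phi Z$ invisible. This contradicts Lemma 6.2(c). ∎

For part (2) we need the same obstruction for Lie algebras. Let $M\colon\mathcal S_*\to\mathcal S_{v_n}\simeq\mathrm{Lie}(\mathrm{Sp}_{T(n)})$ be Heuts's functor. Its restriction to finite complexes is an object $Y_0\in\mathrm{Lie}(\mathcal D)$ with underlying object $\Phi$. Working in setting (L), put
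$$N_k=R_k(\Omega Y_0)\in\mathcal D.$$

**Lemma 6.3.** *The tower $\{V\otimes N_k\}$ is nonzero in $\mathrm{Pro}(\mathcal D)$.*

*Proof.* We recall from [H1, §§2–3] that $M$ preserves finite limits, and that $\mathrm{TQ}(MX)\simeq L\Sigma^\infty iMX$ for an embedding $i\colon\mathcal S_{v_n}\to\mathcal S_*$.

The space $iMX$ is constructed as follows. Choose finite suspensions $W_n$ and $W_{n+1}$ of types $n$ and $n+1$, with $W_{n+1}$ at least as connected as $W_n$. Replace $X$ by its $p$-localized simply connected cover. Take the fibre of $N_{W_{n+1}}X\to N_{W_n}X$, and then its $d'$-connected cover. Here $d'$ is a fixed integer for which $N_{W_{n+1}}$ preserves $d'$-connected spaces. This gives a natural zigzag between $X$ and $iMX$.

Let $W$ be a sufficiently high suspension of $W_n$, and let $X=\Omega(W\wedge Z)$. Then $X$ is $p$-local and $d'$-connected, and
$$N_{W_n}X\simeq\Omega N_{\Sigma W_n}(W\wedge Z)\simeq *.$$
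So for such $X$ every map in the zigzag is a $T(n)$-homology equivalence.

By Lemma 6.2(a) and (b), all positive tensor powers of $\mathrm{TQ}(\Omega Y_0)$ are invisible. By (F5.1), so is each $\phi_k(\Omega Y_0)$. If $\{V\otimes N_k\}$ were pro-zero, then $V\otimes\phi(\Omega Y_0)=\Sigma^{-1}V\otimes\Phi$ would be a retract of some $V\otimes\phi_k(\Omega Y_0)$. This contradicts Lemma 6.2(c). ∎

**Proof of Theorem C(2).** We enlarge $\mathcal D$ so that this nonzero pro-object acquires a nonzero limit. The trivial coalgebras $\mathbb 1\oplus N_j$ form a tower. Define
$$\Gamma\colon\mathcal D\to\mathrm{Sp}_{T(n)},\qquad\Gamma(F)=\mathrm{colim}_j\,\mathrm{map}(\mathbb 1\oplus N_j,F).$$
Mapping out of a cocommutative coalgebra is lax symmetric monoidal. Hence $\Gamma$ is lax symmetric monoidal. It is also exact and accessible.

Let $\mathcal C$ be the Artin gluing along $\Gamma$. Its objects are triples $(F,E,E\to\Gamma F)$ with $F\in\mathcal D$ and $E\in\mathrm{Sp}_{T(n)}$. It is stable and presentably symmetric monoidal, with colimits and tensor products computed on $F$ and $E$ separately. Its mapping spectra are pullbacks of $T(n)$-local spectra, so $\mathcal C$ is a $T(n)$-local category.

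The objects with $E=0$ form a localizing tensor ideal, which the projection identifies with $\mathcal D$. Since $\mathbb L$ is nonunital, $Y_0$ determines a Lie algebra $Y=(Y_0,0)$ in $\mathcal C$, and
$$R_k(\Omega Y)=(N_k,0).$$

The functor $(F,E)\mapsto\mathrm{fib}(E\to\Gamma F)$ is right adjoint to $E\mapsto(0,E)$. It therefore sends $\lim_kR_k(\Omega Y)$ to $\Sigma^{-1}\lim_k\Gamma N_k$. By (F1), the spectrum $DV\otimes V\otimes\lim_k\Gamma N_k$ has as a summand
$$\lim_k\mathrm{colim}_j\,\mathrm{map}(V\otimes N_j,V\otimes N_k),$$
with the colimit taken in spectra. This is the endomorphism spectrum of the pro-object $\{V\otimes N_k\}$, and it is nonzero by Lemma 6.3.

Thus $\lim_kR_k(\Omega Y)\ne0$. By (F5.3), the unit of the adjunction for $U_1$ is not an equivalence at $Y$. Hence $U_1$ is not fully faithful. ∎

## References

[AM] G. Arone, M. Mahowald, *The Goodwillie tower of the identity functor and the unstable periodic homotopy of spheres*, Invent. Math. 135 (1999).

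[B1] A. K. Bousfield, *Localization and periodicity in unstable homotopy theory*, J. Amer. Math. Soc. 7 (1994).

[B2] A. K. Bousfield, *On the telescopic homotopy theory of spaces*, Trans. Amer. Math. Soc. 353 (2001).

[BH] L. Brantner, G. Heuts, *The $v_n$-periodic Goodwillie tower on wedges and cofibres*, arXiv:1612.02694.

[BHS] S. Barkan, G. Heuts, Y. Shi, *On periodic homotopy and homology equivalences of spaces*, arXiv:2604.10867.

[BM] M. Behrens, C. Malin, *Unstable homotopy groups and Lie algebras*, arXiv:2410.18330.

[BR] M. Behrens, C. Rezk, *Spectral algebra models of unstable $v_n$-periodic homotopy theory*, arXiv:1703.02186.

[CSY] S. Carmeli, T. Schlank, L. Yanovski, *Ambidexterity in chromatic homotopy theory*, Invent. Math. 228 (2022).

[DF] E. Dror Farjoun, *Cellular spaces, null spaces and homotopy localization*, Lecture Notes in Math. 1622 (1996).

[G] T. Goodwillie, *Calculus III: Taylor series*, Geom. Topol. 7 (2003).

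[GR] D. Gaitsgory, N. Rozenblyum, *A study in derived algebraic geometry, Vol. II*, Amer. Math. Soc. (2017).

[H1] G. Heuts, *Lie algebras and $v_n$-periodic spaces*, Ann. of Math. 193 (2021).

[H2] G. Heuts, *Koszul duality and a conjecture of Francis–Gaitsgory*, arXiv:2408.06173.

[HA] J. Lurie, *Higher Algebra* (2017).

[He] H. Heine, *A derived Milnor–Moore theorem*, arXiv:2408.06917.

[HS] M. Hopkins, J. Smith, *Nilpotence and stable homotopy theory II*, Ann. of Math. 148 (1998).

[Kj] J. J. Kjaer, *Unstable $v_1$-periodic homotopy of simply connected, finite H-spaces, using Goodwillie calculus*, arXiv:1905.05269.

[Kn] B. Knudsen, *Lie algebras and the (co)homology of configuration spaces*, arXiv:2412.14909.

[Ku1] N. Kuhn, *Tate cohomology and periodic localization of polynomial functors*, Invent. Math. 157 (2004).

[Ku2] N. Kuhn, *A guide to telescopic functors*, Homology Homotopy Appl. 10 (2008).

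[Sn] V. Snaith, *A stable decomposition of $\Omega^nS^nX$*, J. London Math. Soc. 7 (1974).
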